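\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\sg}[1]{\langle #1\rangle}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}

\title{Tight embeddings of the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every tight topological embedding of the complex projective plane that spans $\R^8$ is shown to be projectively equivalent to the Veronese embedding or to the one given by K\"uhnel's nine-vertex triangulation. The main tool is the projection from a face of the convex hull.
\end{abstract}

\section{Introduction}

A compact set $M\subset\R^N$ is \emph{tight} if the restriction $\check H^*(M)\to\check H^*(M\cap h)$ is onto for every closed half-space $h$. Here \v Cech cohomology is taken with coefficients in $\mathbb Z_2$, and the condition is dual to the usual injectivity in homology. The set is \emph{substantial} if no hyperplane contains it. The projective planes over the real numbers, the complex numbers, the quaternions and the octonions have dimension $2d$, with $d=1,2,4,8$, and their Veronese embeddings are tight and substantial in $\R^{3d+2}$. Kuiper \cite{K} showed that no larger ambient dimension is possible, even for topological embeddings.

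For $d=1$, Kuiper and Pohl \cite{KP} proved that there are only two tight substantial topological embeddings in $\R^5$, up to projective transformations: the Veronese surface, and the six-vertex triangulation placed in a $5$-simplex. For $d=2$, the smooth case was settled in \cite{K}. A second example appeared with K\"uhnel's nine-vertex triangulation $\CP_9$, which is tight as a subcomplex of an $8$-simplex \cite{KB}. It has been expected since then that these two are the only examples, a conjecture that originates in Kuiper's work. See \cite{BK} and \cite{Ku} for accounts of the smooth and the polyhedral theories.

We prove this conjecture (Theorem~\ref{main}). No regularity of the embedding is assumed, and the manifold only has to have the mod $2$ homology of $\CP$.

One step of the proof (Lemmas~\ref{lines} and~\ref{all}) adapts an idea from the characterization of complex ellipsoids by Arocha, Bracho and Montejano \cite{ABM}. They regard the boundaries of convex sections as abstract lines, and observe that a certain contact set is closed under these lines. A projection and a topological obstruction then force that set to be either very small or everything. Here the abstract lines are the boundaries of certain faces of the convex hull, which we call windows, and the obstruction is the invariance of domain. The boundaries of the windows are Kuiper's top-cycles, and projecting along them is also his idea \cite{K}. Other antecedents are the shorted operators of Krein and of Anderson and Trapp \cite{AT}, which are the model for Corollary~\ref{short}, the study of convex bodies whose faces form a projective plane \cite{LNT}, and the characterizations of Veronese varieties by families of ovoids \cite{KSV}.

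In Section~2 we show that, seen from a window, the convex hull is the epigraph of a vector valued convex function (Proposition~\ref{graph}). In Section~3 we give a criterion for an embedding to be the Veronese one (Theorem~\ref{veronese}), and a criterion for it to come from a triangulation (Theorem~\ref{simplex}). Both hold for every $d$, and the first one settles the $C^1$ case in all dimensions (Corollary~\ref{C1}). In Section~4 we show that for $d=2$ one of the two criteria always applies.

Throughout, $M$ is a closed connected topological $2d$-manifold whose mod $2$ Betti numbers add up to three. By Poincar\'e duality, its cohomology has a basis $1,\alpha,\alpha^2$ with $\alpha$ of degree $d$. We assume that $M$ is tight and substantial in $\R^{3d+2}$, and we call its convex hull $K$. We place $\R^{3d+2}$ in $V=\R^{3d+3}$ as a hyperplane that misses the origin, and $C$ is the cone over $K$. Points and faces of $K$ are identified with rays and faces of $C$, but the dimension, the boundary and the disjointness of faces always refer to $K$. Thus the linear span $\sg G$ of a face has dimension $\dim G+1$, where $\dim\emptyset=-1$. Faces need not be exposed.

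\section{Windows and their projections}

We write $u\le v$ if $v-u\in C$. A vector $u\in C$ lies in the face generated by $v$ if and only if $\varepsilon u\le v$ for some $\varepsilon>0$. The smallest face containing $G$ and $H$ is $G\vee H$, and the sum of relatively interior points of $G$ and $H$ is relatively interior to $G\vee H$. When $\sg G\cap\sg H=0$, the convex hull of $G\cup H$ is written $G*H$. In particular, $E*z$ is the pyramid with base $E$ and apex $z$.

A \emph{window} is a face $F$ of $K$ such that $\partial F\subset M$ and $F\not\subset M$. Extreme points of $K$ lie in $M$, so \emph{every face that is not contained in $M$ contains a window}. The first lemma is due to Kuiper \cite{K}; we include its short proof.

\begin{lema}\label{windows}
Every window has dimension $d+1$, and its boundary represents the nonzero class of $H_d(M;\mathbb Z_2)$. Any two windows meet.
\end{lema}

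\pf We claim that $\check H^*(M)\to\check H^*(M\cap G\cap h)$ is onto for every face $G$ and every closed half-space $h=\{\varphi\le0\}$. This holds for $G=K$. Suppose it holds for $G$, and let $G'=G\cap\{\psi=0\}$, where $\psi$ is affine and nonnegative on $G$. The sets $M\cap G\cap\{\varphi+n\psi\le 1/n\}$ decrease to $M\cap G'\cap h$, so the claim passes to $G'$ by the continuity of \v Cech cohomology. Every face is reached in finitely many such steps.

If $F$ is a window, then $\partial F$ is a retract of $M\cap F$. Hence $H^*(M)\to H^*(\partial F)$ is onto. The sphere $\partial F$ is therefore connected and has dimension $d$ or $2d$. It cannot have dimension $2d$, because then $\alpha$, and with it $\alpha^2$, would vanish on it. Finally, $\alpha^2\ne0$ says that two cycles in the nonzero class of $H_d(M;\mathbb Z_2)$ have odd intersection number. \qed

\begin{lema}\label{span}
A face $G$ that is not contained in $M$ is spanned by the windows it contains.
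\end{lema}

\pf We use induction on $\dim G$. Suppose a hyperplane $P$ of the affine hull of $G$ contains all the windows of $G$, and let $F$ be one of them. By induction, every proper face of $G$ that is not in $M$ lies in $P$. Thus $M$ contains the closure $B$ of $\partial G\setminus P$. If $P\cap G$ is not a facet of $G$, then $B=\partial G\supset F$, which is false. If it is a facet, then $B$ is a ball that contains the boundary of this facet, and hence contains $\partial F$. This contradicts Lemma~\ref{windows}. \qed

\medskip
Fix a window $F$, a linear complement $V'$ of $\sg F$, and the projection $\pi:V\to V'$ along $\sg F$. The open cone $U=\pi(\operatorname{int}C)$ has dimension $2d+1$. Choose a nonzero linear functional $\ell$ that is nonnegative on $C$ and vanishes on $F$. It is positive on $U$. Put
$$\Omega=U\cap\{\ell=1\},\qquad V_0=V'\cap\ker\ell .$$
Then $\Omega$ is an open convex subset of a translate of $V_0$, and \emph{it has the same dimension as $M$}. For $y\in\Omega$, the fiber $Q_y=\{w\in\sg F\mid y+w\in C\}$ is a closed convex set with recession cone $F$.

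\begin{prop}\label{graph}
There is a continuous map $f:\Omega\to\sg F$ such that $Q_y=f(y)+F$ for every $y\in\Omega$. Its graph $\Gamma=\{y+f(y)\mid y\in\Omega\}$ is an open subset of $M$.
\end{prop}

\pf Give $\sg F$ a scalar product, and let $F^\circ$ be the open convex cone of the vectors $\omega$ with $\omega\cdot u>0$ for all nonzero $u\in F$. Every $\omega\in F^\circ$ attains its minimum on $Q_y$. Let $w$ be a minimizer. No nonzero vector of $F$ can be subtracted from $y+w$ without leaving $C$, so the face generated by $y+w$ is disjoint from $F$. By Lemma~\ref{windows} it contains no window. Therefore $y+w\in M$.

Put $p=w-\omega$, and let $s(y')$ be the point of $Q_{y'}$ nearest to $p$, so that $s(y)=w$. The distance from $p$ to $Q_{y'}$ is a finite convex function of $y'\in\Omega$. It is thus continuous, and so is $s$, because $C$ is closed and nearest points are unique. The point $s(y')$ minimizes the vector $s(y')-p$ on $Q_{y'}$, and this vector is in $F^\circ$ for $y'$ near $y$. Hence $y'\mapsto y'+s(y')$ is a continuous injection of a neighborhood of $y$ into $M$. By the invariance of domain, its image is a neighborhood of $y+w$ in $M$. In particular, $y+w$ is isolated in $M\cap(y+Q_y)$.

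The minimizers of $\omega$ form a convex set, so there is only one. It depends continuously on $\omega$, and by the isolation it is locally constant. So a single point $f(y)$ minimizes every $\omega\in F^\circ$, which means that $Q_y=f(y)+F$. Since $s=f$ near $y$, the map $f$ is continuous and $\Gamma$ is open in $M$. \qed

\begin{cor}\label{short}
For every $c\in C$, the set $\{u\in\sg F\mid u\le c\}$ has a greatest element $c_F$, and $c_F\in F$.
\end{cor}

\pf If $c=y+w$ with $y\in\Omega$, take $c_F=w-f(y)$. By homogeneity, this covers the interior of $C$. In general, fix $c_0\in\operatorname{int}C$. As $\varepsilon$ decreases to $0$, the vectors $(c+\varepsilon c_0)_F$ decrease in $F$, and their limit has the required property. \qed

\medskip
Note that $(c+u)_F=c_F+u$ for $u\in F$. We call $c$ \emph{low} if $c_F=0$, that is, if the face generated by $c$ is disjoint from $F$. Extreme points outside $F$ are low. The vector $c-c_F$ is low and lies in every face that contains $c$. \emph{Two low vectors with the same projection are equal}, because each of their two differences is at most $0$. The points of $\Gamma$ are the low points that project into $U$.

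\begin{cor}\label{pyramid}
Let $F$ be a window and let $G$ be a face.
\begin{enumerate}[(a)]
\item $\sg G\cap\sg F=\sg{G\cap F}$.
\item If $G\cap F$ is a facet of $G$, then $G$ is a pyramid over it.
\item If $F$ is a facet of $G$, then $G=E*v*v'$, where $F=E*v'$ and $E*v$ is another window.
\end{enumerate}
\end{cor}

\pf Let $g$ be relatively interior to $G$ and let $u\in\sg G\cap\sg F$ be small. Then $\pm u\le g$, so $\pm u\le g_F$. As $g_F\in G\cap F$, both $g_F\pm u$ are in $G\cap F$. This gives (a).

In (b), any two extreme points of $G$ outside $F$ can be scaled to have the same projection. They are low, so they coincide.

In (c), we have $G=F*v$ by (b). By Lemma~\ref{span}, $G$ contains another window. It is a facet of $G$, so it has the form $E*v$ with $E$ a facet of $F$. By (b) again, only one extreme point $v'$ of $G$ lies outside $E*v$. \qed

\medskip
A face $A$ is \emph{transversal} to $F$ if $A\cap F=\emptyset$ and $A\vee F=K$. The transversal faces are precisely those generated by points of $\Gamma$. A transversal face is \emph{minimal} if none of its proper faces is transversal. Given a transversal face $A$, we attach to each face $E$ of $F$, the empty one included, the subspace
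$$S_E=V_0\cap\pi\sg{A\vee E}.$$
It grows with $E$. We also use the second differences
$$\delta_v(y)=f(y+v)+f(y-v)-2f(y),$$
which belong to $F$ because $C$ is convex.

\begin{lema}\label{spaces}
Let $A$ be the face generated by $x=y+f(y)$, and let $E,E'$ be faces of $F$.
\begin{enumerate}[(a)]
\item $(A\vee E)\cap F=E$ and $\dim(A\vee E)=\dim S_E+\dim E+1$. In particular, $\dim S_\emptyset=\dim A$.
\item If $\delta_v(y)\in E$, then $v\in S_E$. If $v\in S_E$, then $\delta_{\varepsilon v}(y)\in E$ for all small $\varepsilon$. Consequently, $S_E\cap S_{E'}=S_{E\cap E'}$.
\item If $e$ is an extreme point of $F$, then $A\vee e$ contains a window, and every such window meets $F$ exactly in $e$. Moreover $\dim S_e\ge d$, with equality if and only if $A\vee e$ is itself a window.
\end{enumerate}
\end{lema}

\pf Let $w$ be relatively interior to $E$, with $w=0$ if $E=\emptyset$. Then $x+w$ generates $A\vee E$ and $(x+w)_F=w$. This gives the first formula of (a), and the second follows from Corollary~\ref{pyramid}(a).

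Put $x_\pm=y\pm v+f(y\pm v)$, so that $x_++x_-=2x+\delta_v(y)$. If $\delta_v(y)\in E$, then $x_\pm\in A\vee E$ and $v\in S_E$. Conversely, a small $v\in S_E$ has a small lift $\tilde v\in\sg{A\vee E}$, and $x+w\pm\tilde v\in A\vee E$. The low vectors below these two are $x_\pm$. Hence $x_\pm\in A\vee E$, and $\delta_v(y)\in\sg{A\vee E}\cap F=E$.

Since $\Gamma$ is a graph and is open in $M$, the point $x+te$ is not in $M$ for small $t>0$. So $A\vee e$ contains a window, and the rest of (c) follows from (a) and Lemma~\ref{windows}. \qed

\medskip
Two more lemmas will be used to compare a window with the windows near it.

\begin{lema}\label{moved}
Let $A$ be transversal to $F$, and let $F'$ be a window disjoint from $A$. Then $S_e\ne S_\emptyset$ for all but countably many of the extreme points $e$ of $F$ that lie outside $F'$. If $A$ is minimal, there are no exceptions.
\end{lema}

\pf Suppose $e\notin F'$ and $S_e=S_\emptyset$, so that $\pi\sg{A\vee e}=\pi\sg A$. The face $A\vee e$ contains a window, so it contains an extreme point $u$ of $F'$. This point lies neither in $A$ nor in $F$. It is low, as are the points of $A$, and therefore $\pi(u)\notin\pi(A)$. Note that $\pi$ is injective on $\sg A$, so that $\pi(A)$ is closed.

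Let $x$ be relatively interior to $A$. The segment from $\pi(x)$ to $\pi(u)$ lies in $U\cap\pi\sg A$, except perhaps for its last point. It leaves $\pi(A)$ at the projection of a point of $\partial A$, which is then in $\Gamma$. So $A$ is not minimal.

In any case, $\pi(A\vee e)\setminus\pi(A)$ has interior points in $\pi\sg A$. It remains to see that these sets are disjoint for two different exceptions $e$ and $e'$. The face $(A\vee e)\cap(A\vee e')$ contains $A$, is disjoint from $F$ and projects into $\pi\sg A$. By Corollary~\ref{pyramid}(a) it has the dimension of $A$, so it is $A$. The low vector over a point of $\pi(A\vee e)\cap\pi(A\vee e')$ lies in both faces, and hence in $A$. \qed

\medskip
We say that a sequence of windows $F_n\ne F$ \emph{approaches} $F$ if every compact subset of $K\setminus F$ is disjoint from $F_n$ for large $n$.

\begin{lema}\label{approach}
Let $W$ be a proper linear subspace of $V$ that contains the window $F$. Let $G$ be minimal among the faces that contain $F$ and do not lie in $W$. Then either $F$ is a facet of $G$, or $F$ is approached by a sequence of windows, each of which is contained in a proper face of $G$ that does not lie in $W$.
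\end{lema}

\pf We work in $\R^{3d+2}$. Suppose $F$ is not a facet of $G$, and take $c\in F\setminus M$. It is relatively interior to $F$. No neighborhood of $c$ in $\partial G$ lies in $W$, for otherwise $c$ would be relatively interior to a facet of $G$. So there are points $c_n\in\partial G\setminus W$ that converge to $c$. The face $G_n$ generated by $c_n$ is a proper face of $G$ and does not lie in $W$. By minimality, it does not contain $F$.

Let $\rho$ be an affine retraction onto the affine hull of $F$. Write $c_n$ as a convex combination of at most $3d+3$ extreme points of the slice $G_n\cap\rho^{-1}(\rho(c_n))$, and pass to a subsequence in which the points and the weights converge. A point with positive limit weight converges to a point of $F\cap\rho^{-1}(c)$, that is, to $c$. We obtain extreme points $c_n'$ of the slices with $c_n'\to c$. The slices have codimension at most $d+1$, so the face $F_n\subset G_n$ generated by $c_n'$ has dimension at most $d+1$.

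For large $n$, the distance from $c'_n$ to $M$ exceeds a fixed $r>0$. Hence $F_n$ is a window, and it contains a $(d+1)$-ball of radius $r$ centered at $c_n'$. There is then a fixed $t>0$ such that $c_n'+t(c_n'-u)\in K$ for all $u\in F_n$. If $u$ is a limit point of the $F_n$, it follows that $c+t(c-u)\in K$, and so $u\in F$. \qed

\section{Veronese embeddings and simplices by means of windows}

Let $\mathbb A$ be the normed division algebra of dimension $d\in\{1,2,4,8\}$. The \emph{Veronese embedding} of the projective plane over $\mathbb A$ is the closure of the set of rays spanned by the Hermitian $3\times3$ matrices $\xi\xi^*$, where $\xi=(1,u,v)^T$ and $u,v\in\mathbb A$. In coordinates, these matrices are the vectors
\begin{equation}\label{ver}
(1,\ u,\ v,\ |u|^2,\ |v|^2,\ u\bar v).
\end{equation}
We say that $M$ \emph{is Veronese} if it is projectively equivalent to one of these embeddings.

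\begin{teo}\label{veronese}
If some extreme point of $K$ is transversal to a window, then $d\in\{1,2,4,8\}$ and $M$ is Veronese.
\end{teo}

Let $\Gamma_0\subset\Gamma$ be the set of extreme points transversal to the window $F$. As in \cite{ABM}, we think of the boundaries of the windows as abstract lines. The next two lemmas say that $\Gamma_0$ is closed under the lines that join it to $\partial F$, and that it is therefore empty or all of $\Gamma$.

\begin{lema}\label{lines}
Let $x=y+f(y)\in\Gamma_0$. Then $F$ is strictly convex. For every $e\in\partial F$, the space $S_e$ has dimension $d$, and $D_e=x\vee e$ is a strictly convex window. The set $\partial D_e\setminus\{e\}$ is contained in $\Gamma_0$, and it is the graph of $f$ over $\Omega\cap(y+S_e)$.
\end{lema}

\pf Here $S_\emptyset=0$. By Lemma~\ref{spaces}, the spaces $S_e$ of the extreme points of $F$ have dimension at least $d$ and meet pairwise in $0$. So they have dimension $d$, any two of them span $V_0$, and the faces $D_e$ are windows. If a proper face $E$ of $F$ had two extreme points, then $S_E=V_0$. But $S_E\cap S_e=0$ for $e\notin E$. Thus $F$ is strictly convex.

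A point $e'\in\partial F$ different from $e$ is transversal to $D_e$, since $e\vee e'=F$. By what we have just proved, $D_e$ is strictly convex. Hence every $u\in\partial D_e\setminus\{e\}$ is extreme and satisfies $u\vee e=D_e\ni x$, so that $u\in\Gamma_0$.

The set of $y'\in\Omega$ with $y'+f(y')\in D_e$ is closed in $\Omega$. It is open in $y+S_e$, because $u$ has the same projection as the relatively interior point $u+e$ of $D_e$. So it is the whole convex set $\Omega\cap(y+S_e)$. \qed

\begin{lema}\label{all}
If $x\in\Gamma_0$, then its spaces $S_e$, $e\in\partial F$, cover $V_0$. In particular, $\Gamma_0=\Gamma$.
\end{lema}

\pf Let $\Sigma$ be a small sphere of $V_0$ centered at the origin. By Lemmas~\ref{spaces} and~\ref{lines}, a vector $v\in\Sigma$ is in $S_e$ if and only if $\delta_v(y)$ is on the ray $e$. This condition on $(e,v)$ is closed, so the $d$-dimensional space $S_e$ depends continuously on $e$. The pairs $(e,v)$ then form an $\mathbb S^{d-1}$-bundle over $\partial F$, which is a closed manifold of dimension $2d-1$. The map $(e,v)\mapsto v$ injects it continuously into $\Sigma$. By the invariance of domain, this map is onto. The last assertion follows from Lemma~\ref{lines}. \qed

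\bigskip
\noindent\emph{Proof of Theorem~\ref{veronese}.} Now every $y\in\Omega$ has its spaces $S_e(y)$ and its lines $L_e(y)=\Omega\cap(y+S_e(y))$. If $y'\in L_e(y)$, then $L_e(y')=L_e(y)$, since the two windows coincide. If $e\ne e'$, then $L_e(y)$ meets $L_{e'}(y')$, since the two windows meet at a point outside $F$.

Let $0\ne v\in S_e(y)$ and $y'\in\Omega$. By Lemma~\ref{all}, $v\in S_{e'}(y')$ for some $e'$. If $e'\ne e$, then at a common point $y''$ of the two lines we would have $v\in S_e(y'')\cap S_{e'}(y'')=0$. Hence $S_e=S_e(y)$ does not depend on $y$. Next, let $s\in S_e$ and choose $y'\in\Omega\setminus(y+S_e)$. Then $y+s-y'\in S_{e'}$ for some $e'\ne e$, and $y+s$ is the only possible common point of $L_e(y)$ and $L_{e'}(y')$. So $y+s\in\Omega$, and $\Omega$ is the whole affine space $y+V_0$.

To see that $f$ is quadratic, we use finite differences as in the Darmois--Skitovich theorem. Let $T_v$ be the translation by $v$ and $\Delta_v=T_v-1$. For $v\in S_e$, the function $\Delta_v^2f$ takes its values in $\sg e$. Given $u\in S_e$, choose $e'$ and $e''$ so that $e,e',e''$ are distinct, and write $u=v+w$ with $v\in S_{e'}$ and $w\in S_{e''}$. As $\Delta_u=T_w\Delta_v+\Delta_w$, each term of $\Delta_u^3$ has a factor $\Delta_v^2$ or $\Delta_w^2$. So $\Delta_u^3f$ takes its values in $\sg e\cap(\sg{e'}+\sg{e''})$, which is zero because three extreme points are never collinear. Thus $\Delta_u^3f=0$ for all $u\in V_0$. Being continuous, $f$ is a polynomial of degree at most two.

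After a linear change of coordinates, $\Gamma$ consists of the vectors
$$(1,v,q(v))\in\R\times V_0\times\sg F,$$
where $q$ is a homogeneous quadratic map. For $0\ne v\in S_e$, the vector $q(v)=\delta_v(y)/2$ is on the ray $e$, and it is not zero because $S_\emptyset=0$. Hence the windows $D_e$ are ellipsoids. They too have transversal extreme points, so we may assume from the start that $F$ is an ellipsoid:
$$F=\{(s,t,z)\in\R\times\R\times\R^d\mid s\ge0,\ t\ge0,\ st\ge|z|^2\}.$$
Let $e_1=(1,0,0)$ and $e_2=(0,1,0)$. For $u\in S_{e_1}$ and $v\in S_{e_2}$ we have
$$q(u+v)=\big(|u|^2+b_1(u,v),\ |v|^2+b_2(u,v),\ b(u,v)\big),$$
for suitable Euclidean norms and bilinear maps $b_1,b_2,b$. The first two coordinates are never negative, so $b_1=b_2=0$. Since $q$ takes its values on the boundary of the cone $F$, we get $|b(u,v)|=|u|\,|v|$. By Hurwitz's theorem on the composition of quadratic forms, $d\in\{1,2,4,8\}$ and the three $d$-dimensional spaces can be identified isometrically with $\mathbb A$ so that $b(u,v)=u\bar v$.

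Then $\Gamma$ is the set (\ref{ver}). Its closure is a closed $2d$-manifold contained in the connected $2d$-manifold $M$, so it is $M$. \qed

\begin{cor}\label{C1}
If $M$ is a $C^1$ submanifold, then it is Veronese.
\end{cor}

\pf Let $A$ be transversal to a window $F$, and let $p$ be an extreme point of $A$. The convex set $A\subset M$ lies in the tangent space of $M$ at $p$, and hence in every supporting hyperplane of $K$ through $p$. Since $A\vee F=K$, no such hyperplane contains $F$. So $p$ is transversal to $F$. \qed

\medskip
The second criterion describes the opposite situation.

\begin{teo}\label{simplex}
If every window is a simplex, then $K$ is a simplex and $M$ is a subcomplex of its boundary.
\end{teo}

\pf Let $F$ be a window. By Lemma~\ref{spaces}(c), for each vertex $e$ of $F$ there is a window $D_e$ with $D_e\cap F=\{e\}$. No sequence of windows $F_n$ approaches $F$. Otherwise, some vertex $e$ would lie outside infinitely many $F_n$, and these would meet the facet of $D_e$ opposite to $e$, which is disjoint from $F$. By Lemma~\ref{approach} and Corollary~\ref{pyramid}, $V$ is spanned by $F$ and the points $v$ for which $F*v$ is a face.

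Fix a vertex $e$ of $F$, and let $P$ be the convex cone generated by all the windows that contain $e$. If $F*v$ is a face, there is a window $E*v$ with $E$ a facet of $F$. If $e\in E$, then $v\in P$. If $e\notin E$, then $D_e$ meets $E*v$ and misses $E$, so $v\in D_e\subset P$. Therefore $P$ spans $V$.

For $c\in C$, put $\lambda_e(c)=\max\{t\mid te\le c\}$. If $D$ is a window that contains $e$, then $\lambda_e(c)$ is the $e$-coordinate of $c_D$ in the basis of vertices of $D$. It follows that $\lambda_e(c+p)=\lambda_e(c)+\lambda_e(p)$ for $c\in C$ and $p\in D$, and then for all $p\in P$. Every $c\in C$ satisfies $c+p=p'$ for some $p,p'\in P$, so $\lambda_e$ is the restriction of a linear functional. This functional is $1$ at $e$, and vanishes at every other extreme point of $K$.

Consequently, the vertices of all the windows are linearly independent. By Lemma~\ref{span} they form a basis of $V$, with dual basis $\{\lambda_e\}$. There can be no other extreme point, so $K$ is a simplex.

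The face opposite to a window has dimension $2d$ and contains no window, so it lies in $M$. Let $N$ be the union of these faces. Let $A$ be opposite to $F$, and let $v$ be a vertex of $A$. By Corollary~\ref{pyramid}(c), there is a second window in $F*v$, and the face opposite to it contains the facet of $A$ that omits $v$. So each $(2d-1)$-face of $N$ lies in at least two $2d$-faces of $N$. By the invariance of domain, it lies in exactly two. Thus $N$ is a nonzero mod $2$ cycle of dimension $2d$. A proper closed subset of $M$ has no \v Cech cohomology in degree $2d$, so $N=M$. \qed

\section{There are two tight complex projective planes}

We can now state the main theorem. In this section $d=2$, so that the windows have dimension $3$ and $V_0$ has dimension $4$.

\begin{teo}\label{main}
Let $M\subset\R^8$ be a tight, substantial, closed connected topological $4$-manifold with the mod $2$ Betti numbers of $\CP$. Then $M$ is projectively equivalent to the Veronese embedding of $\CP$, or it is K\"uhnel's triangulation $\CP_9$ embedded as a subcomplex of an $8$-simplex.
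\end{teo}

We shall show that, unless $M$ is Veronese, every window is a tetrahedron. This takes three lemmas.

\begin{lema}\label{tetra}
A window that is a pyramid is a tetrahedron.
\end{lema}

\pf Suppose some window is a pyramid whose base $E$ is not a triangle. By Corollary~\ref{pyramid}(b), every window that contains $E$ is a pyramid $E*z$. Let $Z$ be the set of these apices, and let $H$ be the smallest face that contains $Z$. Since windows meet,
\begin{equation}\label{H}
\text{every window disjoint from $E$ contains $H$.}
\end{equation}
If $F=E*z$ is a window and $A$ is transversal to it, then (\ref{H}) applies to all the windows in $A\vee z$. In particular, $H$ lies in a window and $H\cap F=\{z\}$.

\smallskip
\noindent\emph{Step 1: $E\vee H\ne K$.} Suppose $E\vee H=K$, and take a window $F=E*z$. If $h$ is relatively interior to $H$, then $x=h-h_F$ is a point of $\Gamma\cap H$. So $H$ contains $x\vee z$, and hence a window. Therefore $H$ is a window. By (\ref{H}) and Lemma~\ref{span}, $A\vee z=H$ for every transversal face $A$. Then $\Gamma\subset H$, which is impossible because $\pi\sg H$ has dimension $3$ and $U$ has dimension $5$.

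\smallskip
\noindent\emph{Step 2: some window $F=E*z$ is approached by windows $F_n$, each of which contains at most one point of $E$.} Let $W=\sg{E\vee H}$. Among the faces that do not lie in $W$ and contain a window through $E$, choose one of least dimension, $G$. Let $F=E*z\subset G$ be a window.

Since $E$ is not a triangle, $F$ is not a pyramid over any other of its facets. If $F$ were a facet of $G$, Corollary~\ref{pyramid}(c) would give $G=F*v$ with $v\in Z$, and so $G\subset W$. Hence Lemma~\ref{approach} provides windows $F_n$ that approach $F$, and none of them contains $E$, by the choice of $G$. Nor is $F_n\cap E$ an edge, for then $E$ would be a triangle by Corollary~\ref{pyramid}(b).

We keep this $F$ for the rest of the proof.

\smallskip
\noindent\emph{Step 3: $A\vee z$ is a window for every face $A$ transversal to $F$.} From $S_E\cap S_z=S_\emptyset$ we get
\begin{equation}\label{count}
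\dim(S_E/S_\emptyset)+\dim S_z\le4,
\end{equation}
and we know that $\dim S_z\ge2$.

Take first a minimal $A$, and an $F_n$ disjoint from it. By Lemma~\ref{moved}, $S_e\ne S_\emptyset$ for all the extreme points $e$ of $E$ with at most one exception $e_0$. Suppose $I$ is an edge of $E$ that does not contain $e_0$. Its two ends give $\dim(S_I/S_\emptyset)\ge2$, so $S_I=S_E$ by (\ref{count}). As $E$ has at least four extreme points, there is one, $e\ne e_0$, outside $I$. Then $S_e=S_e\cap S_I=S_\emptyset$, a contradiction. So $E$ has at most two edges, and hence it has uncountably many extreme points.

Now let $A$ be arbitrary, and take again an $F_n$ disjoint from it. By Lemma~\ref{moved}, two extreme points of $E$ satisfy $S_e\ne S_\emptyset$. Thus $\dim(S_E/S_\emptyset)\ge2$, and (\ref{count}) gives $\dim S_z=2$. So $A\vee z$ is a window.

\smallskip
\noindent\emph{Step 4: each window $D=A\vee z$ is a pyramid $H*p$, and $\dim(E\vee p)=5$.} The face $E$ is transversal to $D$. Let $S'$ denote the spaces of this pair, so that $\dim S'_\emptyset=2$. For an extreme point $p$ of $D$, the face $E\vee p$ contains a window and has dimension $\dim S'_p+1\in\{3,4,5\}$.

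If the dimension is $3$, then $E\vee p$ is a window and $p\in Z$. If it is $4$, then $E\vee p=Q*v*v'$ by Corollary~\ref{pyramid}(c). All the $2$-faces of this join other than $Q$ are triangles, so $E=Q$. But $Q$ and one extreme point generate a face of dimension at most $3$, so this case does not occur. The dimension is $5$ for at most one $p$, because $S'_p\cap S'_{p'}=S'_\emptyset$ for $p\ne p'$.

So all the extreme points of $D$ but at most one are in $H$. We have $H\subset D$ by (\ref{H}), and $H\ne D$ by Step 1. The claim follows.

\smallskip
\noindent\emph{Step 5: the contradiction.} Fix one of the windows $H*p_0$ of Step 4. The face $E\vee p_0$ meets it only in $p_0$, and so is disjoint from $H$. By Lemma~\ref{span}, it contains two different windows, whose intersection is a face $B$ of dimension at most $2$. Both windows meet every window $H*p$ and miss $H$. Hence all the apices $p$ of Step 4 are extreme points of $B$.

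Every point of $\Gamma$ lies in one of the windows $H*p$. Therefore $U$ is contained in the sum of the $2$-dimensional space $\pi\sg H$ and the projection of the cone over the extreme points of $B$. This cone has Hausdorff dimension at most $2$, so its image cannot cover an open subset of the $3$-dimensional space $V'/\pi\sg H$. \qed

\begin{lema}\label{two}
If $M$ is not Veronese, then every face $A$ transversal to a window $F$ has dimension at least $2$.
\end{lema}

\pf By Theorem~\ref{veronese}, $A$ is not a point. Suppose $\dim A=1$. Then $V_0/S_\emptyset$ has dimension $3$, and $S_e/S_\emptyset\ne0$ for every extreme point $e$ of $F$.

Let $e$ and $e'$ be different extreme points of $F$. One of $S_e/S_\emptyset$ and $S_{e'}/S_\emptyset$, say the first, has dimension $1$. So $A\vee e$ is a window. If $e\vee e'=F$, then $e'$ is transversal to this window, contrary to Theorem~\ref{veronese}. Hence any two extreme points of $F$ lie in an edge or a facet of $F$.

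For an edge or a facet $E$, the space $S_E/S_\emptyset$ has dimension at least $2$, and it meets $S_e/S_\emptyset$ trivially when $e\notin E$. So its dimension is exactly $2$, and $S_E$ determines $E$. It follows that no edge lies in a facet, and that any two of these faces meet, in exactly one point.

They cannot all be edges, since four extreme points would give two disjoint ones. So there is a facet $E$, and it is strictly convex. By Lemma~\ref{tetra}, $F$ has two extreme points $u,u'$ outside $E$. Let $e_0$ be the point where $u\vee u'$ meets $E$. Given $e\in\partial E\setminus\{e_0\}$, choose $e'\in\partial E\setminus\{e,e_0\}$. The face $u'\vee e'$ contains neither $u$ nor $e$, and it meets $u\vee e$. So $u\vee e$ has three extreme points, and is a facet. We obtain uncountably many facets of $F$, which is absurd. \qed

\begin{lema}\label{last}
If $M$ is not Veronese, then every window $F$ is a pyramid.
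\end{lema}

\pf Apply Lemma~\ref{approach} with $W=\sg F$. If $F$ is a facet of a face, it is a pyramid by Corollary~\ref{pyramid}(c). Otherwise, let $A$ be a minimal transversal face. There is then a window $F'\ne F$ disjoint from $A$. If only one extreme point of $F$ lies outside $F'$, then $F$ is a pyramid with this apex.

Suppose that two of them, $e$ and $e'$, lie outside $F'$. By Lemma~\ref{moved}, $S_e/S_\emptyset$ and $S_{e'}/S_\emptyset$ are nonzero. They meet trivially, so Lemma~\ref{two} gives $\dim A=2$ and $\dim S_e=3$. Then $A\vee e$ has dimension $4$ and contains a window. By Corollary~\ref{pyramid}(c) and Lemma~\ref{tetra}, it is a simplex. But a $2$-face and a vertex of a simplex generate a face of dimension at most $3$. \qed

\bigskip
\noindent\emph{Proof of Theorem~\ref{main}.} Suppose $M$ is not Veronese. By Lemmas~\ref{last} and~\ref{tetra}, every window is a tetrahedron. By Theorem~\ref{simplex}, $K$ is an $8$-simplex and $M$ is a subcomplex of it. This subcomplex contains all the triangles of $K$, because a triangle contains no window.

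The vertex links of a triangulated $4$-manifold are combinatorial $3$-manifolds. Here they have eight vertices, and a closed combinatorial $3$-manifold with fewer than nine vertices is a sphere \cite{BrK}. So $M$ is a combinatorial $4$-manifold with nine vertices, any three of which span a triangle. K\"uhnel and Lassmann \cite{KL} proved that $\CP_9$ is the only such manifold. \qed

\medskip
In particular, $M$ is homeomorphic to $\CP$. So Freedman's fake complex projective plane, which has the same homotopy type, has no tight substantial embedding in $\R^8$.

Section~4 uses the low dimension of the windows, and it leaves open the topological case for $d=4$ and $d=8$: \emph{is every such $M$ either Veronese or a triangulation with $3d+3$ vertices?} By Theorems~\ref{veronese} and~\ref{simplex}, it would suffice to prove that the windows are simplices whenever no extreme point is transversal to any of them.

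\end{document}
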